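\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\Lav}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\cc}{\mathbf c}

\title[Wandering domains over repelling fibers]{Wandering domains for skew products over fibers with only repelling cycles}
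\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a polynomial skew product can have a wandering Fatou component accumulating on an invariant fiber in which every cycle is repelling. This happens for the quadratic maps $(z^2+c+aw^2,\,w-w^2)$, for almost every $a$ and a dense set of $c$ in the boundary of the Mandelbrot set. The orbit of the component is bounded and accumulates on no periodic point. By contrast, the previously known examples of this kind all rely on a parabolic cycle in the fiber.
\end{abstract}

\maketitle

\section{Introduction}

Consider a skew product
\[
F(z,w)=(f(z,w),g(w))
\]
of $\C^2$ with $g(0)=0$. The fiber $\{w=0\}$ is invariant, and $F$ acts on it as the one-dimensional map $f(\cdot,0)$. A basic question is how much of the Fatou set of $F$ near this fiber is accounted for by the dynamics inside the fiber.

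When $0$ is attracting for $g$, the bounded Fatou components of a polynomial $f(\cdot,0)$ bulge to Fatou components of $F$ \cite{Lilov,Ji}. Benini, Potthink and Raissy \cite{BPR} discovered that Baker domains of a transcendental $f(\cdot,0)$ need not bulge; see also \cite{PoR,Po}. The opposite question is whether $F$ can have Fatou components that the fiber does not explain, and in particular wandering ones. For polynomial skew products, wandering components have been excluded near attracting fibers under various hypotheses \cite{Lilov,PS,Ji,JS}. Near linearizable elliptic fibers they were excluded by Ye \cite{Ye}, after work of Peters and Raissy \cite{PR}.

Near parabolic fibers, Sullivan's theorem \cite{Sullivan} has no analogue.

\begin{thm}[{\cite{ABDPR}}]
There are polynomials $f(z)=z+z^2+O(z^3)$ and $g(w)=w-w^2+O(w^3)$ such that $(f(z)+\frac{\pi^2}{4}w,\,g(w))$ has a wandering Fatou component.
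\end{thm}

Further examples appear in \cite{ABP}. The work closest to ours is that of Astorg and Boc Thaler. It concerns the slice $c=1/4$ of the family
\begin{equation}\label{eq:quad}
F_{c,a}(z,w)=(z^2+c+aw^2,\;w-w^2),
\end{equation}
whose members extend to endomorphisms of $\P^2$ of degree two.

\begin{thm}[{\cite{AB}}]
If $\theta>1$ is a Pisot number and $a=\frac14+\frac{\pi^2}{(\log\theta)^2}$, then $F_{1/4,a}$ has a wandering Fatou component.
\end{thm}

In all these examples the fiber still explains the wandering domain. The fiber polynomial has a parabolic point, the wandering orbit accumulates on it, and a resonance between the coefficients makes the orbit shadow a Lavaurs map of that point. One might therefore expect wandering domains of skew products to be tied to indifferent cycles in the fiber. We prove that they are not, and that they occur all along the boundary of the Mandelbrot set $\mathcal M$.

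\begin{mainthm}
For every $a$ in a residual subset of $\C$ of full Lebesgue measure, there is an uncountable dense set of $c\in\partial\mathcal M$ with the following properties.
\begin{itemize}
\item Every cycle of $z^2+c$ in $\C$ is repelling. In particular $z^2+c$ has no bounded Fatou component.
\item The map $F_{c,a}$ in \eqref{eq:quad} has a wandering Fatou component $\Omega$.
\item All orbits in $\Omega$ are bounded and have the same limit set. This set lies in $\{w=0\}$ and contains no periodic point.
\end{itemize}
\end{mainthm}

There are no such components when $z^2+c$ is hyperbolic (Remark~\ref{rem:hyp}). So, if hyperbolicity is dense in the quadratic family, $\partial\mathcal M$ is exactly the closure of the set of $c$ for which they exist. To our knowledge, these are the first wandering domains of polynomial maps of $\C^2$ with bounded orbits whose limit set contains no periodic point. The construction also bears on Dujardin's question about further mechanisms for wandering \cite[Question~3.2(1)]{Duj}. It needs no resonance, and it does not use the homoclinic tangencies of Berger and Biebler \cite{BB}. It applies to general families of entire functions (Theorem~\ref{thm:general}), including the family $z+c+e^{-z}$ of \cite{BPR}. The parameters $c$ are not explicit, and we do not know whether every $a\ne0$ works.

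The idea is as follows. Start with a parabolic parameter $c$ and an open set whose orbit converges to the parabolic cycle. Move $c$ by about $q^{-2}$ to a new parabolic parameter, of about $q$ times the period, at which the old cycle has split into two repelling ones. The orbit does not notice the change for a time of order $q$. It then circles one of the repelling cycles for a time of order $q^2$. When it leaves, the term $aw^2$ has become so small that the new parabolic cycle can capture it. In the course of this passage the orbit forgets its initial $z$-coordinate, so the open set does not spread. Repeating the step infinitely often destroys every parabolic cycle, but keeps the open set.

We use parabolic implosion as developed by Lavaurs, Douady and Shishikura \cite{Lavaurs,Douady,Shishikura}; for non-autonomous versions see \cite{ABDPR,Vivas,ABi}. We also use the rescaling argument of Douady--Hubbard and McMullen \cite{DH,McM}. The late departure from a repelling cycle is akin to the delayed loss of stability studied by Neishtadt \cite{Neishtadt}.

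\subsection*{Structure of the paper}
Section~\ref{sec:prelim} contains the facts on parabolic implosion that we need. Section~\ref{sec:cusps} produces the parabolic parameters. Section~\ref{sec:wandering} derives the Main Theorem from one inductive step, which is proved in Section~\ref{sec:step}.

\subsection*{Notation}
We write $\D(x,r)$ for the open disk of center $x$ and radius $r$, $\D_r=\D(0,r)$, and $\pi_z(z,w)=z$. The letter $C$ stands for positive constants that may change from line to line. We write $A\asymp B$ if $A/C\le B\le CA$.

\section{Preliminaries: Normality, Lavaurs maps, Implosion}\label{sec:prelim}

\subsection{Normality}
As in \cite{BPR}, normality of iterates refers to maps with values in $\P^2$. An open set whose orbit is bounded lies in the Fatou set. A Fatou component $\Omega$ is \emph{wandering} if the sets $F^n(\Omega)$ lie in pairwise distinct Fatou components.

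\subsection{Lavaurs maps}
Let $p(z)=z+z^2$. For $0<\epsilon\le1$, let $\N_\epsilon$ be the set of holomorphic functions $h(z)=z+z^2+O(z^3)$ on $\D_{10}$ with $|h-p|\le\epsilon$. We iterate such maps only as long as the orbit stays in $\D_4$. This is no restriction on the filled Julia set of $p$, which lies in $\overline\D_2$.

The following facts are classical \cite{Douady,Shishikura}. Let $h(z)=z+z^2+(1-\rho)z^3+\cdots$ belong to $\N_1$, and let $\B_h$ be its parabolic basin. There are an attracting Fatou coordinate $\phi_h\colon\B_h\to\C$ and a repelling Fatou parametrization $\psi_h$, with $\phi_h\circ h=\phi_h+1$ and $\psi_h(x+1)=h(\psi_h(x))$. We normalize them by
\begin{equation}\label{eq:fatou}
\phi_h(z)=-\frac1z+\rho\log z+o(1),\qquad \psi_h^{-1}(z)=-\frac1z+\rho\log z+o(1)
\end{equation}
as $z\to0$ with $|\arg z-\pi|<3\pi/4$ and $|\arg z|<3\pi/4$, respectively. Both depend continuously on $h$. The horn map $\phi_h\circ\psi_h$ is defined on an upper half plane and equals $x+o(1)$ as $\Im x\to+\infty$. The \emph{Lavaurs map} of phase $\sigma$ is $\Lav_{h,\sigma}(z)=\psi_h(\phi_h(z)+\sigma)$, wherever this is defined. For $h=p$, the map $\psi_p$ extends to an entire function.

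\subsection{Implosion}
\begin{defn}
A sequence $(h_q)$ of holomorphic functions \emph{implodes at $h\in\N_1$ with phase $\sigma$} if $h_q\to h$ uniformly on $\D_5$, and $h_q$ has fixed points $\alpha=i\pi/q+O(q^{-2})$ and $\beta=-i\pi/q+O(q^{-2})$ with
\[
h_q'(\alpha)=e^{\ell},\qquad P:=2\pi i/\ell=q-\sigma+o(1).
\]
\end{defn}

Fix such a sequence, and take $q$ large. We first construct an approximate Fatou coordinate. Write $h_q(z)=z+(z-\alpha)(z-\beta)k(z)$, and put
\[
Y=\frac{z-\alpha}{z-\beta},\qquad X=\frac{\log Y}{\ell}\pmod{P\Z}.
\]
Under $h_q$, the functions $X$, $\log(z-\beta)$ and $z$ increase respectively by
\[
m_0=\frac1\ell\log\Big(1+\frac{(\alpha-\beta)k}{1+(z-\alpha)k}\Big),\quad m_1=\log\big(1+(z-\alpha)k\big),\quad m_2=h_q(z)-z.
\]
These increments are holomorphic on $\D_{1/10}$, with $m_0(\alpha)=1$ and $m_1(\alpha)=0$. As $q\to\infty$ they converge to $1-\rho z+\cdots$, $z+\cdots$ and $z^2+\cdots$. Choose $\rho_q$, and then $\rho_q'$, so that $m_0-1+\rho_qm_1+\rho_q'm_2$ is divisible by $(z-\alpha)^2(z-\beta)$. Then $\rho_q\to\rho$, and both numbers are bounded by an absolute constant. Set
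\begin{equation}\label{eq:Phi}
\Phi=X+\rho_q\log(z-\beta)+\rho_q'z ,
\end{equation}
where the logarithm has its cut along $\beta-i[0,\infty)$. On a disk $\D_r$ of small absolute radius, and with absolute constants, we have
\begin{equation}\label{eq:step}
\Phi(h_q(z))=\Phi(z)+1+O(|z-\alpha|^2|z-\beta|),\qquad |\Phi'(z)|\le\frac{C}{|z-\alpha||z-\beta|},
\end{equation}
and $|X(h_q(z))-X(z)-1|\le1/2$. Since $z-\beta=(\alpha-\beta)/(1-e^{\ell X})$, we also have
\begin{equation}\label{eq:size}
|z-\beta|^{-1}\asymp\min\big(q,\dist(X,P\Z)\big)\qquad\text{when }|Y|\le3 .
\end{equation}

The first lemma is Lavaurs' theorem, with room for small errors.

\begin{lem}\label{lem:lavaurs}
Let $E$ be a compact set on which $\Lav_{h,\sigma}$ is defined, and let $\eta>0$. There is $\delta>0$ with the following property for large $q$. Every sequence with $z_0\in E$ and $|z_{n+1}-h_q(z_n)|\le\delta q^{-3}$ for $0\le n<q$ stays in $\D_4$, and satisfies $|z_q-\Lav_{h,\sigma}(z_0)|<\eta$.
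\end{lem}

\begin{proof}
Here $o(1)$ denotes a quantity that is small when $N$, and then $q$, are large. By \eqref{eq:fatou}, $\Phi(z_N)=\phi_h(z_0)+N+o(1)$ for the principal branch of $X$.

Put $n'=\min(n,q-n)$, and let $N\le n\le q-N$. As long as $\Phi(z_n)=n+O(1)$, formulas \eqref{eq:Phi} and \eqref{eq:size} give $X(z_n)=n+O(\log n')$ and $|z_n-\alpha|\asymp|z_n-\beta|\asymp1/n'$, and $z_n$ stays away from the cut. By \eqref{eq:step}, the next step then increases $\Phi$ by $1+O((n')^{-3}+\delta/q)$. The errors add up to $O(N^{-2}+\delta)$, so the induction reaches $n=q-N$.

At that time $X-P=-N+O(\log N)$, so $z_{q-N}\sim1/N$, and $\Phi-P=\psi_h^{-1}+o(1)$ at this point. Hence $\psi_h^{-1}(z_{q-N})=\phi_h(z_0)+\sigma-N+o(1)+O(\delta)$. The last $N$ steps give the claim.
\end{proof}

Now assume that $d:=-\Im\sigma\ge1$, so that $\alpha$ is repelling. Define the \emph{height} $H(x)=-\Re(\ell x)/|\ell|$. It satisfies
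\[
H(x+P)=H(x),\qquad H(x+1)=H(x)-\frac{d+o(1)}q,\qquad H(x)=\Im x+O(|x|/q).
\]
The second lemma says that the domain of linearization of $\alpha$ does not shrink to a point.

\begin{lem}\label{lem:koenigs}
There is an absolute constant $H_0$ and, for large $q$, a holomorphic map $\Psi_q\colon\{H>H_0\}\to\D_1$ with the following properties.
\begin{enumerate}
\item $\Psi_q(x+1)=h_q(\Psi_q(x))$, and $\Psi_q(x)=\Psi_q(x')$ if and only if $x-x'\in P\Z$.
\item $q\Psi_q(q\zeta)\to-\pi\cot\pi\zeta$ locally uniformly on $\{\Im\zeta>0\}$.
\item For each $A>0$ there is $C$ such that $|\Psi_q'|\ge q^{-2}/C$ on $\{H_0+3\le H\le Aq\}$.
\item For each $H_1>H_0$ there is a sector $S=\{0<|z|<r_1,\ |\arg z-\frac\pi2|<\frac\pi4\}$, depending only on $H_1$, with the following property. For large $q$, any given compact subset of $S$ lies in $\Psi_q(\{H_1<H<H_2\})$, with $H_2$ independent of $q$.
\end{enumerate}
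\end{lem}

\begin{proof}
The function $\HH=H\circ\Phi$ is single valued on $\mathcal D=\D_r\setminus(\beta-i[0,\infty))$, with $\HH(\alpha)=+\infty$, and
\[
\HH=-|\ell|^{-1}\log|Y|+O\big(1+\big|\log|z-\beta|\big|\big).
\]
This formula has the following consequences.
\begin{itemize}
\item If $|z-\beta|\le1/q$, then $|Y|\ge5/(q|z-\beta|)$, and so $\HH<0$.
\item On the rest of the cut, $\log|Y|\ge1/(Cq|z-\beta|)$, and so $\HH\le C$.
\item If $|z-\beta|\ge20/q$, then $|\log|Y||\le C/(q|z-\beta|)$, and so $\HH\le C/|z-\beta|$.
\end{itemize}
Thus $\HH\le C$ on $\partial\mathcal D$, and on $\{\HH>0\}$ we have
\begin{equation}\label{eq:height}
|Y|\asymp e^{-|\ell|\HH},\qquad 1/q\le|z-\beta|\le C\max(1/q,1/\HH).
\end{equation}

Let $z_{-n}$ be the orbit of $z$ under the inverse branch of $h_q$ near $0$. By \eqref{eq:step}, $\Phi$ varies by $O(1)$ along the segment from $z$ to $z_{-1}$. So this segment stays in $\mathcal D$ when $\HH(z)$ is large.

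Consider at most $q$ consecutive points of this orbit, all with $\HH\ge B$, where $B$ is large. Since $\Re X$ decreases by between $1/2$ and $3/2$ at each step, at most $CD$ of them have $\dist(X,P\Z)\le D$, for any $D\ge1$. The error in \eqref{eq:step} is $O(|Y|^2|z-\beta|^3)$. By \eqref{eq:size} and \eqref{eq:height}, the errors at these points add up to at most
\[
Ce^{-2|\ell|B}(B^{-2}+q^{-2})\le CB^{-2}.
\]
Fix an absolute constant $B$ so large that $\sum_{l\ge0}C(B-1+l/2)^{-2}\le1$. If $\HH(z)\ge B$, induction gives $\HH(z_{-n})\ge B-1+n/(2q)$ for all $n$, and the total error is at most $1$. Hence $z_{-n}\to\alpha$, and $\Theta(z)=\lim(\Phi(z_{-n})+n)$ exists, with $|\Theta-\Phi|\le1$.

The function $e^{\ell\Phi}$ has a simple zero at $\alpha$, so $e^{\ell\Theta}$ is a Koenigs coordinate at $\alpha$. It is injective on $\{\HH\ge B\}$, because the inverse branch is injective. On the boundary of this compact set its modulus is at least $e^{-|\ell|(B+1)}$. Its image therefore contains the open disk of that radius about $0$. Take $H_0=B+1$ and $\Psi_q=\Theta^{-1}$. This gives (1).

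At $z=\Psi_q(x)$ we have $X=x+O(\log q)$, and $z=\beta+(\alpha-\beta)/(1-e^{\ell X})$ gives (2). In the range of (3), \eqref{eq:height} gives
\[
|\Psi_q(x+1)-\Psi_q(x)|\asymp|Y||z-\beta|^2\ge q^{-2}/C,
\]
and Koebe's distortion theorem on $\D(x,2)$ gives (3). Finally, for fixed small $z$ with $|\arg z-\frac\pi2|<\frac\pi4$ and large $q$, we have $\HH(z)=\Im(-1/z)+O(|\log|z||)$. This gives (4).
\end{proof}

\section{Cusps and their successors}\label{sec:cusps}

From now on, $f_c(z)$ is an entire function of $(c,z)$, and no $f_c$ is constant. The constant $\epsilon_0$ in the next definition will be fixed in Proposition~\ref{prop:succ}.

\begin{defn}
A \emph{cusp} is a triple $\cc=(c,Q,L)$, with $Q\ge1$ an integer and $L$ an invertible affine map, such that
\[
h:=L^{-1}\circ f_c^Q\circ L\in\N_{\epsilon_0},\qquad \gamma:=\partial_c(L^{-1}\circ f_c^Q\circ L)(0)\ne0 .
\]
\end{defn}

We find cusps by the rescaling argument of \cite[Chapter V]{DH} and \cite{McM}. Let $u_\tau$ be a holomorphic family of maps with a repelling fixed point $v_\tau$ of multiplier $\lambda_\tau$. Let $\Pi_\tau$ be its Poincar\'e function, so that $\Pi_\tau(\lambda_\tau x)=u_\tau(\Pi_\tau(x))$, $\Pi_\tau(0)=v_\tau$ and $\Pi_\tau'(0)=1$. Let $A_\tau$ be a holomorphic family of germs with a simple critical point $z_\tau$.

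\begin{lem}\label{lem:rescale}
Suppose that $A_\tau(z_\tau)-v_\tau$ has a simple zero at $\tau_0$, and that $\Pi_{\tau_0}$ takes the value $z_{\tau_0}$ at a non-critical point. Put $\lambda=\lambda_{\tau_0}$. Then there are $\tau_j\to\tau_0$ and $k_1,k_2\ne0$ such that, in the coordinates
\[
z=z_{\tau_j}+k_1\lambda^{-j}Z,\qquad \tau=\tau_j+k_2\lambda^{-2j}W,
\]
the maps $u_\tau^j\circ A_\tau$ converge to $Z^2+W$ locally uniformly. The convergence is uniform under small perturbations of the families $u_\tau$ and $A_\tau$.
\end{lem}

\begin{proof}
Let $\Pi_\tau(x_\tau)=z_\tau$. Put $G(z,\tau)=\Pi_\tau^{-1}(A_\tau(z))$, using the inverse branch at $0$. Then $u_\tau^j(A_\tau(z))=\Pi_\tau(\lambda_\tau^jG(z,\tau))$. The equation $G(z_\tau,\tau)=\lambda_\tau^{-j}x_\tau$ has a solution $\tau_j=\tau_0+O(|\lambda|^{-j})$, and $\lambda_{\tau_j}^j/\lambda^j\to1$. Taylor's formula gives
\[
u_\tau^j(A_\tau(z))=z_{\tau_j}+\lambda^{-j}\,\Pi_{\tau_0}'(x_{\tau_0})\big(\tfrac12G_{zz}k_1^2Z^2+G_\tau k_2W+o(1)\big),
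\]
where $G_{zz}$ and $G_\tau$ are evaluated at $(z_{\tau_0},\tau_0)$ and are non-zero. This determines $k_1$ and $k_2$. All these data vary continuously under perturbation, which gives the uniformity.
\end{proof}

We combine this with the implicit function theorem. Any family close enough to $Z^2+W$ on $\D_{12}\times\D_1$ has a parameter near $1/4$ at which it belongs to a prescribed $\N_\epsilon$, after an affine change of variable close to $Z=z+1/2$. Its derivative in $W$ is then close to $1$.

The next proposition approximates each cusp by new ones. The essential point is that the radius $r_0$ is the same for all cusps.

\begin{prop}\label{prop:succ}
There are absolute constants $\epsilon_0,r_0\in(0,1)$, $d_0\ge2$ and integers $j,n_1,n_2\ge0$ with the following properties. We have $\overline\D(-\frac12,\frac14)\subset\B_h$ for all $h\in\N_{\epsilon_0}$. Every cusp $\cc=(c,Q,L)$ has, for large $q$, a \emph{successor}, which is a cusp $\cc_q=(c_q,Q(q+2j),L\circ L_q)$ such that:
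\begin{enumerate}
\item $q^2\gamma(c_q-c)\to\pi^2$, and $h_q=L^{-1}\circ f_{c_q}^Q\circ L$ implodes at $h$ with a phase $\sigma$ satisfying $2\le-\Im\sigma\le d_0$.
\item $L_q$ converges to an affine map $L_\infty$ with $0<|L_\infty'|<1/2$, and $h^{2j}\circ\Lav_{h,\sigma}$ is defined on $L_\infty(\overline\D_{10})\subset\B_h$.
\item The maps $\tilde h_q=L_q^{-1}\circ h_q^{q+2j}\circ L_q$ converge in $\N_{\epsilon_0}$. If $\gamma_q$ is the number $\gamma$ of $\cc_q$, then $\gamma_q/q^3$ has a finite non-zero limit.
\item There is $x_q$, with $H_0+2d_0+20\le H(x_q)=O(1)$, with the following property for large $q$. Every sequence with $z_0\in\Psi_q(\D(x_q,r_0))$ and $z_{n+1}=h_q(z_n)+O(q^{-4})$ stays in $\D_4$ up to time $n_1q+n_2$, and then lies in $L_q(\D(-\frac12,\frac14))$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Choice of a phase for $p$.}
The points $-1\pm i$ form a cycle of $p$ of multiplier $5$. The entire function $\psi_p$ is real and onto, because $p$ has no finite exceptional point. So there is $x^*$ with $\Im x^*\le0$ such that $v=\psi_p(x^*)$ is one of these two points. The critical values of $\psi_p$ lie in the postcritical set, which is real, so $\psi_p'(x^*)\ne0$. For the same reasons, the Poincar\'e function of $p^2$ at $v$ takes the value $-1/2$ at a non-critical point.

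Put $\sigma_0=x^*-\phi_p(-\frac12)$. By \eqref{eq:fatou}, $\Im\phi_p(-\frac12)=\pi$, so $\Im\sigma_0\le-\pi$. Put $d_0=1-\Im\sigma_0$. Lemma~\ref{lem:rescale} applies at $\sigma_0$, with $u=p^2$ and $A_\sigma=\Lav_{p,\sigma}$.

\emph{A route to the critical point.}
Let $S$ be the sector of Lemma~\ref{lem:koenigs} for $H_1=H_0+2d_0+20$. Let $T=\phi_p\circ\psi_p+\sigma_0$, and let $V$ be a high upper half plane. In the coordinate $e^{2\pi ix}$, the map $T$ has a repelling fixed point at $0$.

If $\psi_p(T^n(V))\subset\B_p$ for all $n$, then the iterates near this fixed point omit the open set of points that $\psi_p$ sends to the basin of infinity. This contradicts Montel's theorem. Let $n_1$ be the first $n$ for which the inclusion fails. The connected set $\psi_p(T^{n_1}(V))$ meets $\B_p$, so there is $x\in V$ such that $\psi_p(T^{n_1}(x))$ lies in the Julia set. By periodicity we may assume $|\Re x|\le1$. After moving $x$ slightly, $\psi_p(T^{n_1}(x))$ is an iterated preimage of $-1/2$. If $V$ is high enough, $z^*=\psi_p(x)$ lies in $S$. We have found $z^*\in S$ and $n_1,n_2$ with
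\[
p^{n_2}\circ\Lav_{p,\sigma_0}^{n_1}(z^*)=-1/2 .
\]

\emph{Choice of $\epsilon_0$, $j$ and $r_0$.}
All orbits used so far lie in the filled Julia set of $p$, so these relations are stable under perturbation. Fix a small closed disk $D\subset S$ centered at $z^*$. For $(h,\sigma)$ near $(p,\sigma_0)$, the map $h^{n_2}\circ\Lav_{h,\sigma}^{n_1}$ is defined on $D$ and has uniformly bounded derivative. It maps the concentric disk of half the radius over a fixed neighborhood of $-1/2$.

Choose $\epsilon_0$ small, and then $j$ large. Lemma~\ref{lem:rescale} gives, for every $h\in\N_{\epsilon_0}$, a phase $\sigma$ near $\sigma_0$ and an affine map $L_\infty$ with
\[
L_\infty^{-1}\circ h^{2j}\circ\Lav_{h,\sigma}\circ L_\infty\in\N_{\epsilon_0/2}.
\]
The disk $L_\infty(\D_{10})$ is close to $-1/2$, and $6^{-j}/C\le|L_\infty'|<1/2$. Hence there is $r_0\in(0,1)$, independent of $h$, such that $h^{n_2}\circ\Lav_{h,\sigma}^{n_1}$ maps some disk $\D(z_h,r_0)\subset D$ into $L_\infty(\D(-\frac12,\frac18))$.

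\emph{The successors.}
At the parameter $c+\epsilon/\gamma$, the map $h$ becomes
\[
z+z^2+\epsilon+O(|z|^3+|\epsilon z|+|\epsilon|^2).
\]
On its curve of fixed points, the logarithm $\ell$ of the multiplier is a local coordinate, with $z=\ell/2+O(\ell^2)$ and $\epsilon=-\ell^2/4+O(\ell^3)$. Put $\ell=2\pi i/(q-\sigma')$, with $\sigma'$ near $\sigma$. This gives sequences imploding at $h$ with phase $\sigma'$, and
\[
\epsilon\sim\pi^2q^{-2},\qquad d\epsilon/d\sigma'\sim2\pi^2q^{-3}.
\]
By Lemma~\ref{lem:lavaurs}, their $(q+2j)$-th iterates converge to $h^{2j}\circ\Lav_{h,\sigma'}$, locally uniformly in $(z,\sigma')$. The implicit function theorem now gives $\sigma'_q\to\sigma$ and $L_q\to L_\infty$ satisfying (1)--(3).

By Lemma~\ref{lem:koenigs}(4), $z_h=\Psi_q(x_q)$ with $x_q$ of the required height. Cauchy's estimate gives $|\Psi_q'|\le1$ on $\D(x_q,1)$, so $\Psi_q(\D(x_q,r_0))\subset\D(z_h,r_0)$. Applying Lemma~\ref{lem:lavaurs} $n_1$ times gives (4).
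\end{proof}

Since $p$ is real, the proposition also applies to the complex conjugate family $\overline{f_{\bar c}(\bar z)}$. Conjugating back gives a second sequence of successors, for which the two fixed points exchange roles. We denote the two sequences by $\cc_q^+$ and $\cc_q^-$.

\section{Wandering domains}\label{sec:wandering}

Let $g(w)=w-w^2+O(w^3)$ be entire, and consider
\[
F_{c,a}(z,w)=\big(f_{c+aw^2}(z),\,g(w)\big).
\]
We call $c_*$ a \emph{Misiurewicz parameter} if the hypotheses of Lemma~\ref{lem:rescale} hold at $\tau_0=c_*$, with $u_c$ and $A_c$ both iterates of $f_c$.

\begin{thm}\label{thm:general}
Let $c_*$ be a Misiurewicz parameter. For every $a$ in a residual set of full measure, each neighborhood of $c_*$ contains uncountably many $c$ for which $F_{c,a}$ has a wandering Fatou component $\Omega$ with the following property. All limit functions of the iterates on $\Omega$ are constant, and their values form a compact subset of $\C\times\{0\}$ that contains no periodic point.
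\end{thm}

We need some terminology. Let $\B_g$ be the parabolic basin of $g$, and let $t\colon\B_g\to\C$ be its Fatou coordinate. We regard $t$ also as a function on $\C\times\B_g$. Given a cusp $\cc=(c,Q,L)$ and $a\in\C$, put
\[
b=-\gamma a/Q^2,\qquad \kappa=\tfrac12+\sqrt{\tfrac14+b},\qquad\text{so that }\kappa^2-\kappa=b .
\]
Call $a$ \emph{admissible} if $b\notin\R$ and $\Re\kappa>1$.

Let $K\subset\C\times\B_g$ be compact, and let $m\ge0$. For $\omega\in K$ and a parameter $c+\epsilon/\gamma$, write
\[
F^{m+Qn}_{c+\epsilon/\gamma,\,a}(\omega)=\Big(L(z_n),\frac1{Qs_n}\Big).
\]
Uniformly on $K$, we have $s_{n+1}=s_n+1+O(1/s_n)$ and $s_n=n+O(\log n)$. For two points $\omega,\omega'$ we have $s_n-s_n'\to(t(\omega)-t(\omega'))/Q$. Moreover
\begin{equation}\label{eq:rec}
z_{n+1}=z_n+z_n^2+\epsilon-\frac b{s_n^2}+O\big((|z_n|+|s_n|^{-1}+|\epsilon|^{1/2})^3\big),
\end{equation}
and the remainder is holomorphic in $(z_n,1/s_n,a)$.

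\begin{defn}
The set $K$ is \emph{captured} by $\cc$ at $a$, from time $m$, if $a$ is admissible and, for $\epsilon=0$, we have $z_n\in\D_5$ for all $n\ge0$ and $s_nz_n\to-\kappa$ uniformly on $K$.
\end{defn}

Captured sets lie in parabolic domains of the type found by Hakim \cite{Hakim}; see also \cite{AB}. We need a version that tolerates small $\epsilon$.

\begin{lem}\label{lem:trap}
Let $a_0$ be admissible, and put $\delta_0=(\Re\kappa(a_0)-1)/2$. There is $\theta>0$ with the following property for $a$ near $a_0$. Suppose that $|s_n|\ge1/\theta$, $|\arg s_n|\le\theta$, $|\epsilon s_n^2|\le\theta$ and $|s_nz_n+\kappa|\le\delta_0$. Then
\[
|s_{n+1}z_{n+1}+\kappa|\le\Big(1-\frac1{2|s_n|}\Big)|s_nz_n+\kappa|+C\big(|\epsilon s_n|+|s_n|^{-2}\big)\le\delta_0 .
\]
\end{lem}

\begin{proof}
For $\xi_n=s_nz_n$, equation \eqref{eq:rec} gives
\[
\xi_{n+1}+\kappa=(\xi_n+\kappa)\Big(1+\frac{\xi_n+1-\kappa}{s_n}\Big)+O\big(|\epsilon s_n|+|s_n|^{-2}\big),
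\]
and $\Re(\xi_n+1-\kappa)<-1$. Both inequalities follow when $\theta$ is small.
\end{proof}

For $\epsilon=0$, it follows that $s_nz_n\to-\kappa$ as soon as $|s_nz_n+\kappa|\le\delta_0$ for one sufficiently large $n$. So being captured is an open condition on $a$. Also, at each admissible $a$, every small polydisk around a point with $s_0$ large and positive and $z_0=-\kappa/s_0$ is captured.

The inductive step is the following statement, proved in Section~\ref{sec:step}.

\begin{prop}\label{prop:step}
For every cusp $\cc$ there is a union $\mathcal E$ of two real lines with the following property. Suppose that $K$ is captured by $\cc$ at $a_0\notin\mathcal E$ from time $m$, and that $\diam t(K)<r_0/2$. Then there are a sign $\pm$ and a constant $C$ such that, for all large $q$, the disk $\D(a_0,C/q)$ contains a disk of radius $1/(Cq)$ of values $a$ for which:
\begin{enumerate}
\item $\pi_zF_{c_q^\pm,a}^{m+Qn}(K)\subset L(\D_5)$ for all $n\ge0$;
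\item $K$ is captured by $\cc_q^\pm$ at $a$, from a time congruent to $m$ modulo $Q$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\emph{Choice of $a$.}
Lemma~\ref{lem:rescale} gives a sequence of cusps tending to $c_*$, along which $|\gamma|$ grows exponentially and $Q$ grows linearly. Pass to a subsequence along which $\arg\gamma$ converges. Then every $a$ outside one real line is admissible for all but finitely many of these cusps. Let $\mathcal C$ be the countable set formed by these cusps and all their iterated successors.

Fix $\cc\in\mathcal C$, a time $m$, and a closed polydisk $K$ with rational data and $\diam t(K)<r_0/2$. Let $\mathcal A$ be the open set of $a\notin\mathcal E$ at which $K$ is captured by $\cc$ from time $m$. Let $\mathcal S_q$ be the interior of the set of $a$ for which (1) and (2) hold with one of the two signs. For each $N$, the set $\mathcal A\setminus\bigcup_{q\ge N}\mathcal S_q$ is closed in $\mathcal A$. By Proposition~\ref{prop:step} it has no Lebesgue density point. So it is null and nowhere dense.

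Fix $a$ outside these countably many sets and all the lines above. Then, whenever such a $K$ is captured by some $\cc\in\mathcal C$, conclusions (1) and (2) hold for infinitely many $q$.

\emph{Choice of $c$.}
Take a cusp $\cc_0\in\mathcal C$ as close to $c_*$ as we like, a polydisk $K$ as above that it captures from time $m_0$, and a small closed disk $V_0$ centered at $c_0$. We construct cusps $\cc_k=(c_k,Q_k,L_k)$, each a successor of the previous one, such that $\cc_k$ captures $K$ from a time $m_k$. The times increase, and $m_{k+1}\equiv m_k\pmod{Q_k}$. Put $U_k=L_k(\D_5)$. We also construct nested closed disks $V_k$ centered at $c_k$, with radii tending to $0$. For $c\in V_{k+1}$ we require:
\begin{enumerate}
\item[(i)] $\pi_zF_{c,a}^{n}(K)\subset U_k$ for all $n\equiv m_k\pmod{Q_k}$ with $m_k\le n\le m_{k+1}$.
\item[(ii)] $\pi_zF_{c,a}^{Q_kl}(\overline U_{k+1}\times\overline\D_{\delta_k})\subset U_k$ for $0\le l\le Q_{k+1}/Q_k$. Here $\delta_k>0$ bounds $|w|$ on $F^n_{c,a}(K)$ for all $n\ge m_{k+1}$.
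\item[(iii)] $f_c$ has no periodic point of period at most $k$ in $\overline U_{k+1}$.
\end{enumerate}

Given $\cc_k$, choose a successor $\cc_{k+1}$ that satisfies (1) and (2), with $q$ large. By Proposition~\ref{prop:succ}(2), $\overline U_{k+1}$ lies in a compact subset of the parabolic basin of $f_{c_k}$ that does not depend on $q$. So (iii) holds at $c_{k+1}$. By Lemma~\ref{lem:lavaurs}, (ii) holds at $c_{k+1}$ for $w=0$, and hence for some $\delta_k>0$. Now choose $m_{k+1}$ large, which is possible because it can be increased by multiples of $Q_{k+1}$. Then (i) holds at $c_{k+1}$ by (1). The three conditions are open in $c$, so they hold on a small disk $V_{k+1}\subset\operatorname{int}V_k$.

Let $\{c\}=\bigcap V_k$. At each step we can choose between two disjoint disks $V_{k+1}$, so we obtain uncountably many values of $c$.

\emph{The wandering domain.}
Write $F=F_{c,a}$ and $f=f_c$. Conditions (i) and (ii) give
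\begin{equation}\label{eq:confined}
\pi_zF^{m_k+Q_kn}(K)\subset U_k\qquad\text{for all }k,n\ge0 .
\end{equation}
Indeed, on the time interval $[m_l,m_{l+1}]$ with $l\ge k$, use (i) at level $l$, and then (ii) at the levels $l-1,\dots,k$.

So the orbit of $K$ is bounded. Its accumulation set $\Lambda\subset\C\times\{0\}$ is compact and forward invariant. By \eqref{eq:confined}, every orbit in $\Lambda$ meets $\overline U_k\times\{0\}$ for every $k$. By (iii), $\Lambda$ contains no periodic point. The disks $\overline U_k$ are nested and shrink to a point $z_\infty$. Thus $F^{m_k}\to(z_\infty,0)\in\Lambda$ on $K$.

The map $F$ is open, since its fibers are discrete. So $F^l(\operatorname{int}K)$ lies in a Fatou component $\Omega_l$. Suppose that $\Omega_l=\Omega_{l+n}$ with $n\ge1$. By normality and the identity principle, $F^{m_k-l}\to(z_\infty,0)$ on $\Omega_l$. Evaluating at $F^{l+n}(\omega)$, with $\omega\in\operatorname{int}K$, gives $F^n(z_\infty,0)=(z_\infty,0)$. This is impossible, so $\Omega=\Omega_0$ is wandering.

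Finally, suppose that some limit function is non-constant on $\operatorname{int}K$. Then its image contains $D\times\{0\}$ for some disk $D$, and the $f$-orbit of $D$ is bounded. By \eqref{eq:confined}, a subsequence of the iterates of $f$ converges to $z_\infty$ on $D$. The argument of the last paragraph shows that $D$ lies in a wandering domain of $f$. But an entire function has no wandering domain with bounded orbit. This is Sullivan's theorem \cite{Sullivan} for polynomials, and \cite[Theorem~1.2]{PRW} for transcendental functions. So all limit functions are constant on $\operatorname{int}K$, and hence on $\Omega$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $f_c(z)=z^2+c$. The parameters at which $0$ is strictly preperiodic form a countable dense subset of $\partial\mathcal M$. They are Misiurewicz parameters in our sense. Indeed, the simple zero is the transversality theorem of Douady and Hubbard \cite[Chapter V]{DH}. The Poincar\'e function is onto, and its critical values lie in the postcritical set, which does not contain $0$. Take $a$ in the intersection of the corresponding sets given by Theorem~\ref{thm:general}.

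We add one requirement to the construction. By (iii), the parabolic cycle of $f_{c_{k+1}}$ has period greater than $k$. A quadratic polynomial has at most one non-repelling cycle in $\C$. So we may shrink $V_{k+1}$ until, for all $c\in V_{k+1}$, every cycle of period at most $k$ is repelling. At the limit parameter $c$, every cycle is then repelling, and there is no bounded Fatou component by Sullivan's theorem and the classification of periodic components. Moreover $c\in\partial\mathcal M$, as a limit of parabolic parameters.
\end{proof}

\begin{rem}\label{rem:hyp}
If $z^2+c$ is hyperbolic, then $F_{c,a}$ has no wandering component with bounded orbits. Indeed, such a component contains a point with $w\in\B_g$, whose limit set lies in the filled Julia set of the fiber. If this limit set meets an attracting basin, the orbit enters the product of a small disk and a petal of $g$. This product is invariant under an iterate, so the component is preperiodic. Otherwise the limit set lies in the Julia set. Then $\partial_z\pi_zF_{c,a}^n\to\infty$ at a point of the component, which contradicts normality.
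\end{rem}

\begin{rem}
Theorem~\ref{thm:general} applies to $f_c(z)=z+c+e^{-z}$ at $c_*=\lambda-1$, where $\lambda$ is any non-zero root of $(1-\lambda)e^\lambda=1$. The expansion $\sum_{n\ge2}(n-1)\lambda^n/n!=0$ shows that $|\lambda|>1$. The critical value $f_{c_*}(0)=\lambda$ is a fixed point of multiplier $\lambda$, and the derivative in the transversality condition is $1+1/c_*\ne0$. The postcritical set $\lambda+2\pi i\Z$ does not contain $0$. The Poincar\'e function takes the value $0$, since $0$ has infinitely many preimages.
\end{rem}

\section{From one cusp to the next}\label{sec:step}

It remains to prove Proposition~\ref{prop:step}. Let $\kappa_0=\kappa(a_0)$. After complex conjugation we may assume that $\Im\kappa_0<0$, or equivalently $\Im b(a_0)<0$. We use the successors $\cc_q=\cc_q^+$, so that $c_q=c+\epsilon/\gamma$ with $q^2\epsilon\to\pi^2$. Constants may now depend on $\cc$, $K$, $m$ and $a_0$.

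The function $\kappa(a)$ is locally invertible. We consider the values of $a$ near $a_0$ given by
\[
\kappa(a)=\kappa_0+\chi/q,\qquad|\chi|\le2d_0+10 .
\]
Let $(z_n,s_n)$ be the orbit of $\omega\in K$ under $F_{c_q,a}$, in the coordinates of $\cc$. We compare it with the orbit $(z_n^0,s_n^0)$ of a fixed point of reference $\omega^0\in K$ under $F_{c_q,a_0}$. Put
\[
\Delta=\frac{t(\omega)-t(\omega^0)}Q,\qquad\text{so that }|\Delta|<r_0/2\text{ and }s_n-s_n^0\to\Delta .
\]
All estimates are uniform in $\omega$ and $\chi$. We follow the orbit through three stages.

\subsection{Times of order $q$}
Let $J_\nu$ be the Bessel function, and put
\[
u(\tau)=\sqrt\tau\,J_{\kappa-1/2}(\pi\tau),\qquad y(\tau,\kappa)=-u'(\tau)/u(\tau).
\]
Then $u''+(\pi^2-b/\tau^2)u=0$, and $u\sim\mathrm{const}\cdot\tau^\kappa$ at $0$. Since $(\Im\bar uu')'=\Im b\,|u|^2/\tau^2$, we have $\Im\bar uu'<0$ for $\tau>0$. So $u$ has no positive zero, and $y$ solves
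\begin{equation}\label{eq:riccati}
y'=y^2+\pi^2-b/\tau^2\qquad\text{on }(0,\infty).
\end{equation}

\begin{lem}\label{lem:bessel}
Let $\tau>0$ and $n=\lfloor\tau q\rfloor$. For large $q$ the orbit stays in $\D_5$ up to time $n$. As $q\to\infty$,
\[
qz_n\to y(\tau,\kappa_0),\qquad q^2(z_n-z_n^0)-\big(\Delta\,\partial_\tau y+\chi\,\partial_\kappa y\big)(\tau,\kappa_0)\to0 .
\]
\end{lem}

\begin{proof}
Fix a large $N$. Up to time $N$, the orbit converges to the captured orbit under $F_{c,a_0}$. By Lemma~\ref{lem:trap}, there is $\tau_1>0$ such that $|s_nz_n+\kappa|\le\delta_0$ for $N\le n\le\tau_1q$.

On compact intervals of $\tau>0$, and as long as $qz_n$ is bounded, \eqref{eq:rec} is an Euler scheme for \eqref{eq:riccati}. Its step is $1/q$, and its error per step is $o(1/q)$. So any subsequential limit $\hat y$ of $qz_{\lfloor\tau q\rfloor}$ on $(0,\tau_1]$ solves \eqref{eq:riccati}, and $|\tau\hat y+\kappa_0|\le\delta_0$. The exponents of the linear equation at $0$ are $\kappa_0$ and $1-\kappa_0$. Hence every solution of \eqref{eq:riccati} other than $y$ has $\tau\hat y\to\kappa_0-1$ as $\tau\to0$. Since $|2\kappa_0-1|>\delta_0$, we get $\hat y=y$. The convergence extends to all $\tau>0$, because $y$ has no pole.

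Put $D_n=z_n-z_n^0$. For $N\le n=O(q)$, subtracting the two recurrences and using Cauchy's estimates on the remainder gives
\begin{equation}\label{eq:diff}
D_{n+1}=\big(1+z_n+z_n^0+O(n^{-2})\big)D_n-\frac{b(a)}{s_n^2}+\frac{b(a_0)}{(s_n^0)^2}+O(n^{-4}).
\end{equation}
The inhomogeneous term is $O(n^{-3})$. For $n\le\tau_1q$ we have
\[
n\Re(z_n+z_n^0)\le-2\Re\kappa_0+2\delta_0+o(1)=-(\Re\kappa_0+1)+o(1),
\]
and $\Re\kappa_0+1>2$. By induction, $|D_n|\le Cn^{-2}$ in this range.

Pass to a subsequence along which $\Delta$, $\chi$ and $q^2D_{\lfloor\tau q\rfloor}$ converge. By \eqref{eq:diff}, the limit $D(\tau)$ solves
\[
D'=2yD+2b\Delta\tau^{-3}-(2\kappa_0-1)\chi\tau^{-2},
\]
and $D=O(\tau^{-2})$ at $0$. The function $\Delta\,\partial_\tau y+\chi\,\partial_\kappa y$ has the same two properties. The difference is a multiple of $u^{-2}$, and $|u^{-2}|\asymp\tau^{-2\Re\kappa_0}$ with $\Re\kappa_0>1$. So the difference vanishes.
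\end{proof}

\subsection{Times of order $q^2$}
\begin{lem}\label{lem:steer}
For large $q$ there are a time $n_*\ge q^2/C$ and a disk of values of $\chi$, of radius $r_0/2$, with the following property. For these $\chi$ and all $\omega\in K$, the orbit stays in $\D_5$ up to time $n_*$, and $z_{n_*}\in\Psi_q(\D(x_q,r_0))$.
\end{lem}

\begin{proof}
Put $\eta=-\Im\kappa_0/2>0$. Hankel's asymptotic formula \cite[\S7.21]{Watson} gives
\[
y=-\pi\cot\pi\zeta,\qquad \zeta(\tau,\kappa)=\tau-\tfrac12(\kappa-1)+O(1/\tau).
\]
This holds uniformly for $\kappa$ near $\kappa_0$ and large $\tau$ in a thin strip around the positive axis. Hence $\Im\zeta=\eta+O(1/\tau)$ at $\kappa_0$ for real $\tau$. By Cauchy's estimates, $\partial_\tau\zeta=1+O(1/\tau)$ and $\partial_\kappa\zeta=-\frac12+O(1/\tau)$.

Let $T$ be large; the constants below do not depend on it. Put $n_T=\lfloor Tq\rfloor$. By Lemma~\ref{lem:bessel} and Lemma~\ref{lem:koenigs}(2), at time $n=n_T$ we can write $z_n=\Psi_q(x_n)$ and $z_n^0=\Psi_q(x_n^0)$. We have $H(x_n^0)=q(\eta+O(1/T))$ and
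\begin{equation}\label{eq:shift}
x_n-x_n^0=\Delta-\chi/2+O(1/T)+o(1).
\end{equation}
We show that \eqref{eq:shift} persists as long as $H(x_n^0)\ge H_0+d_0+15$.

We have $z_{n+1}=h_q(z_n)+O(s_n^{-2})$, with a remainder that is holomorphic in $(z_n,s_n,a)$. By Lemma~\ref{lem:koenigs}(1),(3) and Koebe's one-quarter theorem, this reads
\[
x_{n+1}=x_n+1+R(x_n,s_n,a),\qquad|R|\le Cq^2/n^2 .
\]
Here $R$ is holomorphic for $H_0+5<H(x)<2\eta q$, for $|s-n|<n/2$, and for $a$ in a fixed neighborhood of $a_0$. On the smaller range $H_0+8\le H(x)\le\frac74\eta q$, Cauchy's estimates give
\[
|\partial_xR|\le\frac{Cq^2}{n^2(H(x)-H_0)},\qquad|\partial_sR|\le\frac{Cq^2}{n^3},\qquad|\partial_aR|\le\frac{Cq^2}{n^2}.
\]

Put $\bar n=\lfloor\eta q^2/(4d_0)\rfloor$, and $d=-\Im\sigma$. Since $\sum_{n\ge n_T}q^2/n^2\le Cq/T$, the height of $x_n^0$ stays between $\eta q/2$ and $3\eta q/2$ for $n\le\bar n$. For $n\ge\bar n$ we have $R=O(q^{-2})$, so the height decreases by $(d+o(1))/q$ at each step. Therefore, at points within distance $d_0+7$ of the reference orbit,
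\[
\sum_n|\partial_xR|\le\sum_{n\ge n_T}\frac{Cq}{n^2}+\frac C{q^2}\sum_{n\ge\bar n}\frac1{H(x_n^0)-H_0}\le\frac CT+\frac{C\log q}q .
\]
Since $s_n-s_n^0=O(1)$ and $a-a_0=O(1/q)$, the other two derivatives contribute at most $C/T$ in total to $x_n-x_n^0$. By Gronwall's inequality, \eqref{eq:shift} persists. Fix $T$ so that its error terms are less than $r_0/4$ for large $q$.

After time $\bar n$, the point $x_n^0$ winds around the cylinder $\C/P\Z$ in steps of length $1+o(1)$. It descends by $d+o(1)$ in each turn. So there is a time $n_*\ge\bar n$ at which it lies within $d_0+2$ of a point $x'\in x_q+P\Z$. Up to that time its height is at least $H_0+d_0+15$.

The values of $\chi$ with $|x_{n_*}^0-\chi/2-x'|<r_0/4$ form a disk of radius $r_0/2$, contained in $\{|\chi|\le2d_0+10\}$. For these values, \eqref{eq:shift} gives $|x_{n_*}-x'|<r_0$ for every $\omega\in K$.
\end{proof}

\subsection{Capture by the successor}
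\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $\chi$ lie in the disk of Lemma~\ref{lem:steer}. The corresponding values of $a$ lie in $\D(a_0,C/q)$ and contain a disk of radius $1/(Cq)$. From time $n_*$ on we have $w=O(q^{-2})$, and so $z_{n+1}=h_q(z_n)+O(q^{-4})$ while $z_n\in\D_5$. By Proposition~\ref{prop:succ}(4), the orbit stays in $\D_4$ until it enters $L_q(\D(-\frac12,\frac14))$, at time $n_*+n_1q+n_2$.

Restart the clock at that time. Mark with a tilde the objects attached to $\cc_q$, so that $\tilde Q=Q(q+2j)$ and $\tilde L=L\circ L_q$. Below, $o(1)$ is uniform in $n$ as $q\to\infty$. We have
\[
\tilde z_0\in\D(-\tfrac12,\tfrac14),\qquad|\tilde s_n|\ge q/C,\qquad\arg\tilde s_n=o(1),\qquad\tilde s_{n+1}=\tilde s_n+1+o(1).
\]
By Proposition~\ref{prop:succ}(3), $\tilde b=-\gamma_qa/\tilde Q^2=q(\Gamma a_0+o(1))$, where $\Gamma\ne0$ depends only on $\cc$. Let $\mathcal E$ consist of the line $\{a:\Gamma a\in\R\}$ and the corresponding line for the other sign. Since $a_0\notin\mathcal E$, we get $|\tilde\kappa|\asymp\sqrt q$ and $\arg\tilde\kappa\to\vartheta$, with $0<|\vartheta|<\pi/2$. In particular $a$ is admissible for $\cc_q$.

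\emph{The return map.}
By Lemma~\ref{lem:lavaurs} there is $\delta>0$ such that
\[
\tilde L^{-1}\circ f_{c_q+\epsilon_{\tilde Q}}\circ\dots\circ f_{c_q+\epsilon_1}\circ\tilde L(z)
\]
is bounded independently of $q$ for $|z|\le6$ and $\max|\epsilon_l|\le\delta q^{-3}$. The same lemma shows that the intermediate points at multiples of $Q$ lie in $L(\D_4)$. So conclusion (1) will follow once we know that $\tilde z_n\in\D_5$ for all $n$.

Along our orbit, $\epsilon_l=aw^2(1+O(1/q))$, where $w=O(q^{-2})$ is the base point at the start of the return. We apply Cauchy's estimates along complex lines in the polydisk $\{\max|\epsilon_l|\le\delta q^{-3}\}$, and then in $z$. Since $|\gamma_q|\asymp q^3$, this gives
\[
\tilde z_{n+1}=\tilde h_q(\tilde z_n)+\gamma_qaw^2\big(1+O(|\tilde z_n|+1/q)\big)\qquad\text{for }\tilde z_n\in\D_5 .
\]
Put $\mu_n=\tilde\kappa/\tilde s_n$. Then $|\mu_n|$ is decreasing and $O(q^{-1/2})$, and $\sum|\mu_n|=\infty$. Also $\arg\mu_n=\vartheta+o(1)$ and $\mu_{n+1}=\mu_n+o(\mu_n^2)$. The recurrence becomes
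\[
\tilde z_{n+1}=\tilde z_n+\tilde z_n^2-\mu_n^2+O\big((|\tilde z_n|+o(1))(|\tilde z_n|^2+|\mu_n|^2)\big).
\]

\emph{Convergence.}
Put $Z_n=(\tilde z_n+\mu_n)/(\tilde z_n-\mu_n)$. If $|Z_n|\le1$, then $|\tilde z_n-\mu_n|\ge\max(|\tilde z_n|,|\mu_n|)$. If in addition $\tilde z_n$ is small, a first order expansion gives
\[
Z_{n+1}=(1-2\mu_n)Z_n+O\big((|\tilde z_n|+o(1))|\mu_n|\big).
\]
Put $\delta_1=\frac1{12}\cos\vartheta$. There is a small $r>0$ such that, for large $q$, the conditions $|Z_n|\le1$ and $|\tilde z_n|\le r$ imply
\begin{equation}\label{eq:contract}
|Z_{n+1}|\le\max\big(\delta_1,\;|Z_n|-\tfrac12\delta_1|\mu_n|\cos\vartheta\big).
\end{equation}
The inequality $|Z_n|\le1-2|\mu_n|/r$ implies $|\tilde z_n|\le2|\mu_n|/(1-|Z_n|)\le r$. By \eqref{eq:contract}, it therefore passes from $n$ to $n+1$.

This inequality holds at some time $N$ independent of $q$. Indeed, the maps $\tilde h_q$ converge, and $\overline\D(-\frac12,\frac14)$ lies in the basin of their limit. So for large $N$, and then large $q$, the orbit stays in $\D_4$ up to time $N$, and $N\tilde z_N$ is close to $-1$. Then
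\[
|Z_N|=1+2\Re(\mu_N/\tilde z_N)+O(N^2|\mu_N|^2)\le1-N|\mu_N|\cos\vartheta ,
\]
which suffices when $N\cos\vartheta\ge2/r$.

Thus $|\tilde z_n|\le r$ for all $n\ge N$, which proves (1). Since $\sum|\mu_n|=\infty$, \eqref{eq:contract} gives $|Z_n|\le\delta_1$ for all large $n$, uniformly on $K$. For such $n$,
\[
|\tilde s_n\tilde z_n+\tilde\kappa|=|\tilde\kappa|\,\frac{2|Z_n|}{|1-Z_n|}\le3\delta_1|\tilde\kappa|\le\tfrac12(\Re\tilde\kappa-1).
\]
By Lemma~\ref{lem:trap}, applied to $\cc_q$ with $\epsilon=0$, we get $\tilde s_n\tilde z_n\to-\tilde\kappa$ uniformly on $K$. This proves (2).
\end{proof}

\end{document}
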